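# Local weight-monodromy for singular varieties over $p$-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearby cycles of the intersection complex of a singular variety over a $p$-adic field. We prove that they are monodromy-pure, on every integral model, if the variety is a good quotient of a smooth variety, or of a rationally smooth local complete intersection, by a reductive group. This covers all quotient singularities and all strict toroidal embeddings. For arbitrary local complete intersections we prove the injectivity half of monodromy-purity for the constant sheaf. We then show that purity for all singularities is equivalent to Deligne's global weight-monodromy conjecture, and that it suffices to treat cones over smooth projective varieties.

## 1. Introduction

This paper has two main results. Both concern the mixed characteristic analogue of Gabber's theorem that the nearby cycles of an intersection complex are monodromy-pure [BB, Theorem 5.1.2]. The first proves this analogue for a large class of singular varieties. The second shows that the general case is equivalent to the global weight-monodromy conjecture.

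We fix a finite extension $K$ of $\mathbf Q_p$ with residue field $k$, a prime $\ell\ne p$, and $\Lambda=\overline{\mathbf Q}_\ell$.

### 1.1. Singular generic fibers

Let $\mathcal X$ be a *model* of a $K$-variety $X$, meaning a flat finite type $\mathcal O_K$-scheme with generic fiber $X$. Let $\Psi$ be its nearby cycles functor. Hansen and Zavyalov proved that $\Psi\mathrm{IC}_X$ is a mixed perverse sheaf [HZ, Theorem 1.2.1].

For a mixed perverse sheaf $\mathcal F$ on Deligne's topos, the monodromy operator induces maps between the graded pieces of the weight filtration,
$$N^r\colon \mathrm{gr}_{w+r}\mathcal F\longrightarrow(\mathrm{gr}_{w-r}\mathcal F)(-r),\qquad r\ge1. \tag{1.1}$$
The sheaf $\mathcal F$ is *monodromy-pure of weight $w$* exactly when all these maps are bijective. We call it *$w$-bounded* if they are all injective. The statement one would like to have is the following.

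**Conjecture 1.1.1.** Let $X$ have pure dimension $d$. Then $\Psi\mathrm{IC}_X$ is monodromy-pure of weight $d$ on every model of $X$.

The closest earlier result is [HZ, Theorem 1.4.3]. It gives purity for formal models with smooth generic fiber, provided that, étale locally on the model, the generic fiber is étale over a polydisc. We allow singularities and put no condition on the model.

**Theorem 1.1.2** (Theorem 4.4.2). Let $X$ be a $K$-variety of pure dimension $d$. Suppose that $X$ is a good quotient $S/\!\!/G$, where $G$ is reductive, possibly disconnected, and $S$ is smooth or, more generally, a rationally smooth local complete intersection. Then $\Psi\mathrm{IC}_X$ is monodromy-pure of weight $d$ on every model of $X$.

**Example 1.1.3.** The theorem applies to the following varieties, and to any variety smooth over one of them.

1. Varieties with quotient singularities. Take for $S$ the frame bundle of the canonical smooth Deligne–Mumford stack over $X$.
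2. Toroidal embeddings without self-intersection, with boundary components $D_1,\dots,D_r$. Take $S=\operatorname{Spec}_X\bigoplus_{a\in\mathbf Z^r}\mathcal O(\sum a_iD_i)$, which is smooth by Cox's construction.
3. Moduli spaces of semistable vector bundles on a smooth projective curve.

**Remark 1.1.4.** An affine admissible formal scheme with smooth generic fiber is the completion of a model of a smooth variety [Te, Theorem 3.1.3]. By [HZ, Theorem A.4.4], the case where $G=1$ and $S$ is smooth therefore contains [HZ, Conjecture 1.4.2].

The singular case does not follow formally from the smooth one by resolving singularities. Lu and Zheng showed that projective pushforward need not preserve monodromy-purity [LZ, Theorem 1.9].

We also prove a relative statement for projective quotients (Corollary 4.3.2). For the constant sheaf, one half of purity holds without rational smoothness.

**Theorem 1.1.5** (Theorem 4.2.1). Let $X$ be a local complete intersection of pure dimension $d$. Then the perverse sheaf $\Psi\Lambda_X[d]$ is $d$-bounded on every model of $X$.

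To prove these theorems, we first reduce to a statement about compactly supported cohomology of affine varieties. We then pass to a frame bundle and replace the group by its maximal torus. The resulting quotient is open in a degenerate complete intersection in a toric variety. Deforming its equations brings us to Scholze's theorem [Sch, Theorem 9.6], which is our only input from perfectoid geometry.

Several of these ideas have precedents. Scholl [Sco] obtained weight bounds by deforming to smooth hypersurfaces. The passage to a maximal torus is modelled on [ES] and [Ma].

### 1.2. From the local to the global conjecture

Deligne's conjecture asserts that $H^j(Y)$ is monodromy-pure of weight $j$ for every smooth proper $K$-variety $Y$. The route from local to global purity proposed in [HZ, Question 1.4.9] is ruled out by the examples of [LZ]. Allowing a single singular point provides another route.

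**Theorem 1.2.1** (Corollary 5.2.3). For fixed $K$ and $\ell$, the following are equivalent:

1. Deligne's conjecture holds for all smooth proper $K$-varieties;
2. Conjecture 1.1.1 holds;
3. Conjecture 1.1.1 holds for the model given by the affine cone over any flat closed subscheme $\mathcal Y\subset\mathbf P^n_{\mathcal O_K}$ with smooth equidimensional generic fiber.

We do not prove these equivalent statements. For the cones $C$ in (3), we prove unconditionally that $\Psi\mathrm{IC}_C$ is $(\dim C+1)$-bounded (Corollary 5.1.3). Deligne's conjecture is thus equivalent to lowering this bound by one.

**Remark 1.2.2.** Esnault and Kerz deduce Deligne's conjecture from a conjecture on nearby cycles of all geometrically semisimple arithmetic perverse sheaves [EK, Conjecture 9.7]. M. Saito deduces it from the standard conjectures [Sa]. Theorem 1.2.1 needs only constant coefficients and isolated singularities. Its proof combines a Fourier transform on the cone with an antisymmetrization argument on $\mathcal Y\times\mathcal Y$.

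### 1.3. Terminology

A *variety* is a separated $K$-scheme of finite type. Cohomology of varieties and of special fibers is geometric, and functors on sheaves are derived. Purity and boundedness are insensitive to finite extensions of $K$, which we make freely. We abbreviate "local complete intersection" to *lci*.

A variety is *rationally smooth* if each connected component has some pure dimension $n$ and its fundamental class $\Lambda\to\omega(-n)[-2n]$ is an isomorphism. This property is smooth-local and passes to quotients by finite groups. It implies that connected components are irreducible.

The functor $\Psi$ is perverse exact. It commutes with duality, proper pushforward, smooth pullback and external products [Il, §4]. All nearby cycles below are mixed by [HZ, Theorems 1.2.1 and 1.2.5].

By *Artin vanishing* we mean that, for affine $f$, the functor $f_*$ is right and $f_!$ is left perverse exact. If $i$ is a closed immersion defined by $\nu$ equations, then $i^*$ has perverse amplitude in $[-\nu,0]$, and $i^!$ has amplitude in $[0,\nu]$. See [BBD, §4.1] for both facts.

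We use the decomposition theorem [BBD, §6.2] over $K$ itself. For a projective morphism with rationally smooth source, relative hard Lefschetz splits the direct image of $\Lambda$ into shifted perverse sheaves over $K$ [De]. The further decomposition by supports is canonical, so it is also defined over $K$.

## 2. Bounded sheaves on Deligne's topos

This section reduces boundedness of nearby cycles to a statement about affine $K$-varieties. It also gives a way to verify that statement by deformation.

### 2.1. A local criterion

Let $Y$ be a finite type $k$-scheme and $\mathcal F$ a mixed perverse sheaf on $Y\times_s\eta$. For $Y=\operatorname{Spec}k$, this is a mixed Galois representation. Morphisms are strict for the weight filtration [HZ, Theorem 1.1.2], so each $\mathrm{gr}_i$ is exact.

**Lemma 2.1.1.**

1. $\mathcal F$ is $w$-bounded if and only if $\ker N^r$ has weights $\le w+r-1$ for all $r\ge1$. Hence $w$-boundedness is stable under subobjects and extensions, and implies $(w+1)$-boundedness.
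2. Kernels and cokernels of morphisms between monodromy-pure objects of weight $w$ are monodromy-pure of weight $w$.
3. If $\mathcal F$ is $w$-bounded and $\mathbf D\mathcal F\simeq\mathcal F(w)$, then $\mathcal F$ is monodromy-pure of weight $w$.

*Proof.* We have $\mathrm{gr}_i\ker N^r=\ker(N^r|\mathrm{gr}_i\mathcal F)$. Injectivity of $N^{r'}$ on a graded piece implies that of $N^r$ for $r\le r'$. This gives (1). Part (2) follows from the exactness of $\mathrm{gr}_i$. In (3), duality shows that the source and target of (1.1) have the same finite length. ∎

**Lemma 2.1.2.** $\mathcal F$ is $w$-bounded if and only if $H^0_c(U,\mathcal F)$ is $w$-bounded for every affine $U$ étale over $Y$.

*Proof.* By the dual of [BBD, Théorème 5.2.1], a mixed perverse sheaf $\mathcal G$ has weights $\le a$ if and only if every $H^0_c(U,\mathcal G)$ does. Apply this to $\mathcal G=\ker N^r$. By Artin vanishing, $H^0_c(U,-)$ is left exact on perverse sheaves, so it commutes with forming $\ker N^r$. Now use Lemma 2.1.1(1). ∎

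### 2.2. Passing to the special fiber

**Lemma 2.2.1.** Let $\mathcal U$ be an affine model of $U$, and let $\mathcal G$ be a perverse sheaf on $U$. There is a Galois-equivariant injection
$$H^0_c(\mathcal U_s,\Psi\mathcal G)\hookrightarrow H^0_c(U,\mathcal G).$$

*Proof.* By duality, it suffices to show that $H^0(U,\mathcal G)\to H^0(\mathcal U_s,\Psi\mathcal G)$ is surjective for every perverse $\mathcal G$. Choose a lattice. Since inverse limits of finite groups are exact, we may instead take a constructible $\mathcal G\in{}^pD^{\le0}$ with finite coefficients. After extending $K$, the inertia group $I$ acts trivially on both groups.

Let $\mathcal U'$ be the base change of $\mathcal U$ to the strict henselization of $\mathcal O_K$. Let $j$ and $i$ be the inclusions of its generic and special fibers. Gabber's affine Lefschetz theorem [ILO, Exp. XV, Théorème 1.1.2] gives $H^m(\mathcal U',j_!\mathcal H)=0$ for $m>\dim\operatorname{Supp}\mathcal H+1$, for any constructible sheaf $\mathcal H$ on the generic fiber. Hence $H^2(\mathcal U',j_!\mathcal G)=0$, and
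$$H^1(\mathcal U',j_*\mathcal G)\to H^1(\mathcal U'_s,i^*j_*\mathcal G)$$
is surjective.

This surjection is obtained by applying $H^1(I,-)$ to $R\Gamma(U,\mathcal G)\to R\Gamma(\mathcal U_s,\Psi\mathcal G)$. Both complexes lie in degrees $\le0$, and $I$ has $\ell$-cohomological dimension one. So the surjection is a Tate twist of the map on $H^0$. ∎

**Corollary 2.2.2.** Let $\mathcal G$ be a perverse sheaf on $X$, and let $\mathcal X$ be a model on which $\Psi\mathcal G$ is mixed. If $H^0_c(U,\mathcal G)$ is $w$-bounded for every affine $U$ étale over $X$, then $\Psi\mathcal G$ is $w$-bounded.

*Proof.* We may assume that $\mathcal X$ is affine. Every affine étale $\mathcal X_s$-scheme lifts to an affine étale $\mathcal X$-scheme [St, Tag 04D1]. Apply Lemmas 2.2.1 and 2.1.2. ∎

### 2.3. Moving in a family

The proof of the next lemma is a variant of Kisin's local constancy argument [Ki].

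**Lemma 2.3.1.** Let $A$ be an affine space of dimension $\nu$ over $K$. Let $\mathcal G\in{}^pD^{\ge\nu}(A)$, let $\sigma\in A(K)$, and let $A^\circ\subset A$ be a dense open. After a finite extension of $K$, there are a point $t\in A^\circ(K)$ and an equivariant injection $H^0(\mathcal G_\sigma)\hookrightarrow H^0(\mathcal G_t)$.

*Proof.* Restricting to a line through $\sigma$ that meets $A^\circ$, we may assume that $\nu=1$. Then $\mathcal G\in D^{\ge0}$, and its costalk at $\sigma$ lies in degrees $\ge1$. Shrink $A^\circ$ so that it misses $\sigma$ and $\mathcal L=\mathcal H^0(\mathcal G)|_{A^\circ}$ is lisse. Then $H^0(\mathcal G_\sigma)$ injects into the invariants of $\mathcal L$ under the geometric local monodromy at $\sigma$.

Pass to a finite étale cover of $A^\circ$ on which $\mathcal L$ has pro-$\ell$ arithmetic monodromy. Let $C$ be the normalization of $A$ in this cover. After extending $K$, choose $c\in C(K)$ above $\sigma$ and a local parameter $x$ at $c$. Put $B=\mathcal O_K[[x]]$. After rescaling $x$, Taylor expansion defines a morphism $\operatorname{Spec}B[1/p]\to C$ such that $\operatorname{Spec}B[1/px]$ lies over $A^\circ$.

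By Abhyankar's lemma [SGA1, Exp. XIII, §5], the pullback of $\mathcal L$ is trivialized by
$$(B[1/px]\otimes_K\overline K)[x^{1/\ell^\infty}].$$
It is therefore a representation $L$ of the Galois group $\Gamma$ of this cover, which is an extension of $G_K$ by $\mathbf Z_\ell(1)$. The local invariants at $c$ form the $G_K$-module $L^{\mathbf Z_\ell(1)}$.

The point $x=p$ lies over some $t\in A^\circ(K)$ and gives a section $G_K\to\Gamma$. The restriction of $L$ along this section is $\mathcal L_t$, and it contains $L^{\mathbf Z_\ell(1)}$. ∎

## 3. Families of complete intersections

Here we turn Scholze's theorem into a bound that applies to every member of a toric family, including the singular ones.

### 3.1. General members

By [Sch, Theorem 9.6], Deligne's conjecture holds for a geometrically connected smooth proper variety that is a set-theoretic complete intersection in a smooth projective toric variety. The Cayley trick removes the connectedness assumption in our situation.

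**Lemma 3.1.1.** Let $Y$ be the zero locus of a transversal section of a direct sum $\mathcal E$ of $c$ line bundles on a smooth projective toric variety $\Theta$. Then $Y$ satisfies Deligne's conjecture.

*Proof.* Multiplying $\Theta$ by $\mathbf P^2$ and adding two linear equations, we may assume that $c\ge2$. The section defines a smooth hypersurface $Y'$ in the toric variety $\mathbf P(\mathcal E)$ of rank one quotients. The fibers of $Y'\to\Theta$ are projective spaces, so $Y'$ is geometrically connected and Scholze's theorem applies to it.

The subvariety $\mathbf P(\mathcal E|_Y)\subset Y'$ has normal bundle $\ker(\mathcal E\to\mathcal O(1))$. The top Chern class of this bundle has degree $\pm1$ on the fibers over $Y$. Hence pullback followed by the Gysin map is a split injection $H^j(Y)(1-c)\to H^{j+2c-2}(Y')$. ∎

**Lemma 3.1.2.** Let $D$ be a strict normal crossings divisor in a smooth projective variety $Y$. Suppose that $Y$ and all intersections of components of $D$ satisfy Deligne's conjecture. Then $H^j_c(Y\setminus D)$ is $j$-bounded for all $j$.

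*Proof.* Let $D^{(a)}$ be the disjoint union of the $a$-fold intersections, with $D^{(0)}=Y$. The spectral sequence $E_1^{a,b}=H^b(D^{(a)})\Rightarrow H^{a+b}_c(Y\setminus D)$ degenerates at $E_2$ by Hodge theory. By Lemma 2.1.1(2), $E_2^{a,b}$ is monodromy-pure of weight $b\le a+b$. We conclude by Lemma 2.1.1(1). ∎

### 3.2. Special members

**Construction 3.2.1.** Let $\Theta$ be a normal toric variety with split torus $O$, projective over an affine variety $\Theta_0$. Let $A_1,\dots,A_c\subset K[O]$ be nonzero finite-dimensional subspaces spanned by characters. Put $A=\prod A_i$ and $\nu=\dim A$. Let $\mathbf Z\subset\Theta\times A$ be the closure of the universal zero locus in $O\times A$. It is irreducible of dimension $\dim O-c+\nu$.

By subdividing fans, choose a smooth projective toric compactification $\overline\Theta$ of $O$ with two properties:

- each $A_i$ defines a base point free linear system on $\overline\Theta$;
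- the complement $\widetilde\Theta$ of some toric divisor maps properly and birationally to $\Theta$.

The universal zero locus $\widetilde{\mathbf Z}\subset\widetilde\Theta\times A$ of these systems is a vector bundle over $\widetilde\Theta$. It gives a projective resolution $\rho\colon\widetilde{\mathbf Z}\to\mathbf Z$. For the projective morphism $h\colon\widetilde{\mathbf Z}\to\Theta_0\times A$, choose a decomposition
$$h_*\Lambda\simeq\bigoplus_j\mathcal Q^j[-j],\qquad \mathcal Q^j[\nu]\ \text{perverse}.$$

**Proposition 3.2.2.** Let $\sigma\in A(K)$, and let $i$ be the inclusion of $\Theta_0\times\{\sigma\}$. Then
$$i^*\mathcal Q^j\in{}^pD^{\ge0},\qquad i^!\mathcal Q^j[2\nu]\in{}^pD^{\le0},$$
and $H^0_c(\Theta_0,i^*\mathcal Q^j)$ is $j$-bounded.

*Proof.* The first two claims are the amplitude estimates of §1.3.

Let $\mathrm{pr}\colon\Theta_0\times A\to A$ be the projection. By Artin vanishing, $\mathrm{pr}_!\mathcal Q^j\in{}^pD^{\ge\nu}(A)$. Lemma 2.3.1 and proper base change embed $H^0_c(\Theta_0,i^*\mathcal Q^j)$ into a direct summand of $H^j_c(\widetilde{\mathbf Z}_t)$, with $t$ in any prescribed dense open.

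For general $t$, the equations are transversal on every orbit closure of $\overline\Theta$, by Bertini's theorem. Then $H^j_c(\widetilde{\mathbf Z}_t)$ is $j$-bounded by Lemmas 3.1.1 and 3.1.2. ∎

## 4. Local weight-monodromy for quotients

We now prove Theorems 1.1.2 and 1.1.5. Until §4.4, the group $G$ is a product of general linear groups.

### 4.1. Frames and tori

**Lemma 4.1.1.** Let $S$ be an affine lci $G$-variety of pure dimension. There exist

- a $G$-equivariant $\mathrm{GL}_r$-torsor $S'\to S$;
- representations $E$ and $E'$ of $G'=G\times\mathrm{GL}_r$ with $\dim E-\dim E'=\dim S'$;
- an equivariant polynomial map $\sigma\colon E\to E'$,

such that $S'$ is equivariantly isomorphic to an open and closed subscheme of $\sigma^{-1}(0)$.

*Proof.* Embed $S$ equivariantly in a representation $E_0$, with conormal bundle $\mathcal N_0$. Let $S'$ be the frame bundle of $\mathcal N_0$. The cotangent complex of $S'$ has class $[E_0^\vee]-[\mathcal N_0]+[\mathfrak{gl}_r^\vee]$ in $K_0^{G'}(S')$. This class comes from the representation ring, because $\mathcal N_0$ becomes the standard representation on $S'$. The same therefore holds for the conormal bundle $\mathcal N_1$ of any equivariant embedding of $S'$ in a representation $E_1$.

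Since $S'$ is affine and $G'$ is linearly reductive, exact sequences of equivariant bundles split. Moreover, every equivariant bundle is a summand of some $\mathcal O\otimes U$. Hence
$$\mathcal N_1\oplus(\mathcal O\otimes U_1)\simeq\mathcal O\otimes U_2$$
for suitable representations $U_1,U_2$.

Put $E=E_1\oplus U_1^\vee$, and let $J$ be the ideal of $S'\times\{0\}$. Then $J/J^2\simeq\mathcal O\otimes U_2$. An equivariant lift $U_2\to J$ defines $\sigma\colon E\to U_2^\vee$. By Nakayama's lemma, it generates $J$ near $S'$. ∎

**Lemma 4.1.2.** Let $T\subset G$ be the diagonal torus, and put $2m=\dim G/T$. Then $H^i_c(G/T)=0$ for $i<2m$, and $H^i(G/T)=0$ for $i>2m$. The natural map
$$H^{2m}_c(G/T)\to H^{2m}(G/T)\simeq\Lambda(-m)$$
is an isomorphism.

*Proof.* The variety $G/T$ is an $\mathbf A^m$-bundle over the flag variety, which computes all the groups. Over $\mathbf C$, it is diffeomorphic to the tangent bundle of the flag manifold. The natural map is multiplication by the self-intersection of the zero section. Up to sign, this is the order of the Weyl group. ∎

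We will apply Construction 3.2.1 as follows. Let a split torus $T$ act diagonally on $E=\mathbf A^e$. Let $\theta$ be a character for which $E$ has stable points. Then $\Theta=E/\!\!/_\theta T$ is toric with torus $O=\mathbf G_m^e/T$, and it is projective over $\Theta_0=E/\!\!/T$. A space spanned by monomials of a single $T$-weight becomes a subspace of $K[O]$ after division by one of these monomials.

### 4.2. Local complete intersections

**Theorem 4.2.1.** Let $X$ be lci of pure dimension $d$. Then $\Psi\Lambda_X[d]$ is $d$-bounded on every model.

*Proof.* The complex $\Lambda_X[d]$ is perverse by §1.3. By Corollary 2.2.2, it suffices to show that $H^d_c(X)$ is $d$-bounded when $X$ is affine.

Apply Lemma 4.1.1 with $S=X$ and $G=1$. Let $T\subset\mathrm{GL}_r$ be the diagonal torus, and put $W=S'/T$. This is a $\mathrm{GL}_r/T$-bundle over $X$, of dimension $n=d+2m$. Lemma 4.1.2, Artin vanishing and the Leray spectral sequence give
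$$H^n_c(W)\simeq H^d_c(X)(-m).$$

Diagonalize the $T$-actions on $E$ and $E'$, and write $\sigma=(\sigma_1,\dots,\sigma_c)$. Let $A_i$ consist of all polynomials of the same weight as $\sigma_i$, up to a large degree. The $T$-orbits in $S'$ are closed and free, so we may arrange that no $A_i$ has a common zero on $S'$.

Apply Construction 3.2.1 with $\theta$ trivial. The universal zero locus in $E\times A$ is a vector bundle over a neighborhood of $S'$, and $E\to\Theta_0$ is a $T$-torsor near $W$. Thus $\mathbf Z$ is smooth along $W\times\{\sigma\}$, which is open and closed in the fiber $\mathbf Z_\sigma$.

Since $\mathrm{IC}_{\mathbf Z}$ is a summand of $\mathcal Q^n[\nu]$, the sheaf $\Lambda_W[n]$ is a summand of $i^*\mathcal Q^n$. By Proposition 3.2.2, $H^n_c(W)$ is $n$-bounded. ∎

### 4.3. Projective quotients

**Proposition 4.3.1.** Let $S$ be an affine lci $G$-variety of pure dimension, and put $X=S/\!\!/G$. Let $\theta$ be a character of $G$. Suppose that the semistable locus $S^\theta$ is rationally smooth and has finite stabilizers. Let $f\colon S^\theta/G\to X$ be the resulting projective morphism. Then $H^0_c(X,{}^p\mathcal H^j(f_*\Lambda))$ is $j$-bounded for all $j$.

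*Proof.* Replacing $(S,G)$ by the pair $(S',G')$ of Lemma 4.1.1 does not change $f$. So we may assume that $S$ is open and closed in $\sigma^{-1}(0)\subset E$ and has the expected dimension.

We treat one geometrically connected component $S^\circ$ of $S^\theta$ at a time. It is irreducible and $G$-stable. Put $Z=S^\circ/G$, and restrict $f$ to $Z$. Choose $G$-invariant polynomials on $E$ that embed $X$ in some $\mathbf A^b$, and regard $f$ as a map to $\mathbf A^b$.

All orbits in $S^\theta$ have the same dimension, so they are closed in the semistable locus of $E$. The points of $S^\circ$ are therefore $G$-stable, hence $T$-stable by the Hilbert–Mumford criterion. Put $W=S^\circ/T$ and $n=\dim W$. Then $W$ is rationally smooth. Let $g\colon W\to Z$ be the projection, and put $\varphi=fg$.

*Step 1. The complex $f_*\Lambda(-m)[-2m]$ is a retract through $\varphi_!\Lambda\to\varphi_*\Lambda$.*

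The morphism $[S^\circ/T]\to[S^\circ/G]$ is a $G/T$-bundle with connected structure group. Both stacks are separated Deligne–Mumford stacks, with coarse spaces $W$ and $Z$. Since $\Lambda$ has characteristic zero, $R^ig_!\Lambda$ and $R^ig_*\Lambda$ are constant with values $H^i_c(G/T)$ and $H^i(G/T)$.

By Lemma 4.1.2, truncation gives maps
$$\Lambda_Z(-m)[-2m]\to g_!\Lambda\to g_*\Lambda\to\Lambda_Z(-m)[-2m]$$
whose composite is an isomorphism. Now apply $f_*=f_!$.

*Step 2. We place $W$ in a toric family.*

Diagonalize the $T$-actions, and write $E=\mathbf A^e$ and $\sigma=(\sigma_1,\dots,\sigma_c)$. Let $A_i$ be the span of the monomials occurring in $\sigma_i$. Let $\mathbf V\subset E\times A$ be the universal zero locus. Choose an irreducible component $\mathbf V_1$ containing $S^\circ\times\{\sigma\}$.

Krull's theorem gives $\dim\mathbf V_1\ge e-c+\nu$. Equality holds, because the fiber over $\sigma$ has the open subset $S^\circ$ of dimension $e-c$.

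Over each orbit of $\mathbf G_m^e$, the scheme $\mathbf V$ is a vector bundle. So $\mathbf V_1$ is the closure of the part of $\mathbf V$ over a single orbit. Replace $E$ by the closure of this orbit, restrict the $A_i$ to it, and discard those that become zero. By the dimension count above, this preserves the equality $e-c=\dim S^\circ$. From now on we use only the $T$-action on $E$.

After this replacement, $S^\circ\times\{\sigma\}$ lies in the closure of the universal zero locus in $\mathbf G_m^e\times A$. Apply Construction 3.2.1 to $\Theta=E/\!\!/_\theta T$. The quotient is geometric on the stable locus. Giving all schemes their reduced structure, we obtain an open immersion
$$u\colon W\hookrightarrow\mathbf Z_\sigma,\qquad \dim\mathbf Z=n+\nu.$$
The chosen invariants define an affine morphism $q\colon\Theta_0\to\mathbf A^b$. The map $\varphi$ is the composite $W\to\mathbf Z_\sigma\to\Theta_0\to\mathbf A^b$.

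*Step 3. We factor $\varphi_!\Lambda\to\varphi_*\Lambda$ through the family.*

Let $\iota\colon\mathbf Z_\sigma\to\mathbf Z$ be the inclusion. The class of the point $\sigma\in A$ defines a natural transformation $\iota^*\to\iota^!(\nu)[2\nu]$. By the projection formula, it is compatible with proper pushforward over $A$.

Pullback and pushforward along $\rho$ give maps
$$\Lambda\to\rho_*\Lambda\to\omega_{\mathbf Z}(-n-\nu)[-2n-2\nu],$$
whose composite is the fundamental class of $\mathbf Z$. We deduce maps
$$\Lambda\to\iota^*\rho_*\Lambda\to\iota^!\rho_*\Lambda(\nu)[2\nu]\to\omega_{\mathbf Z_\sigma}(-n)[-2n].$$
Their composite is the refined Gysin pullback of $[\mathbf Z]$. Since $W$ has the expected dimension, this class restricts on $W$ to a positive multiple of $[W]$; see [Fu, Proposition 7.1 and §19.2]. As $W$ is rationally smooth, the composite is an isomorphism over $W$.

Consequently $u_!\Lambda\to u_*\Lambda$ factors through the middle arrow. Push forward along the proper map $\mathbf Z_\sigma\to\Theta_0$, and then apply $q_!\to q_*$. We find that $\varphi_!\Lambda\to\varphi_*\Lambda$ factors through $\bigoplus_a\alpha_a[-a]$, where
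$$\alpha_a\colon q_!i^*\mathcal Q^a\to q_*i^!\mathcal Q^a(\nu)[2\nu].$$

*Step 4. We conclude.*

By Proposition 3.2.2 and Artin vanishing, the source of $\alpha_a$ lies in ${}^pD^{\ge0}$ and its target lies in ${}^pD^{\le0}$. So $\alpha_a$ vanishes on perverse cohomology in every nonzero degree.

Together with Step 1, this shows that ${}^p\mathcal H^j(f_*\Lambda)(-m)$ is a direct summand of ${}^p\mathcal H^0(q_!i^*\mathcal Q^{j+2m})$. Artin vanishing on $\mathbf A^b$ gives
$$H^0_c\bigl(\mathbf A^b,{}^p\mathcal H^0(q_!i^*\mathcal Q^{j+2m})\bigr)=H^0_c(\Theta_0,i^*\mathcal Q^{j+2m}).$$
The right side is $(j+2m)$-bounded by Proposition 3.2.2. ∎

**Corollary 4.3.2.** Let $S\to X$ be a good quotient by $G$, with $S$ lci of pure dimension. Form $S^\theta$ locally over $X$. Suppose that it is rationally smooth with finite stabilizers, and let $f\colon S^\theta/G\to X$ be the projection. Then ${}^p\mathcal H^j(\Psi f_*\Lambda)$ is monodromy-pure of weight $j$, for all $j$ and every model of $X$.

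*Proof.* The hypotheses are stable under étale base change on $X$. So $j$-boundedness follows from Proposition 4.3.1 and Corollary 2.2.2. Duality and relative hard Lefschetz give $\mathbf D\,{}^p\mathcal H^j(f_*\Lambda)\simeq{}^p\mathcal H^j(f_*\Lambda)(j)$. Apply Lemma 2.1.1(3). ∎

### 4.4. The intersection complex

It remains to deal with infinite stabilizers. The use of a flag variety for this purpose is borrowed from [DH].

**Lemma 4.4.1.** Let $\mathrm{GL}_n$ act on an affine variety $S$. There are a product of general linear groups $G^+=\mathrm{GL}_n\times H$, a representation $V$ and a character $\theta$ such that:

1. $(S\times V)/\!\!/G^+=S/\!\!/\mathrm{GL}_n$;
2. $(S\times V)^\theta$ has finite stabilizers and surjects onto $S$.

*Proof.* Let $\mathrm{Fl}$ be the variety of complete flags in $K^n$. Put
$$F=\mathbf P(\operatorname{End}(K^n)\oplus K)\times\mathrm{Fl},$$
where the first factor parametrizes lines and $\mathrm{GL}_n$ acts on matrices by left multiplication. Then $F$ is the standard GIT quotient of
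$$V=\operatorname{End}(K^n)\oplus K\oplus\bigoplus_{i<n}\operatorname{Hom}(K^i,K^{i+1})$$
by $H=\mathbf G_m\times\prod_{i<n}\mathrm{GL}_i$. Since $K[V]^H=K$, we get (1).

Characters of $G^+$ correspond to elements of $\operatorname{Pic}^{\mathrm{GL}_n}(F)=\mathbf Z\oplus X^*(T)$, where $T\subset\mathrm{GL}_n$ is the diagonal torus. If $\theta$ corresponds to an ample $L$, then $(S\times V)^\theta$ is an $H$-torsor over the $L$-semistable locus of $S\times F$.

Suppose that an $L$-semistable point has infinite stabilizer. Then so does a point whose orbit is closed in the semistable locus. The stabilizer of the latter point is reductive, so it contains a nontrivial torus. After translating, we get a semistable point $x$ with the standard flag whose connected stabilizer $T_x\subset T$ is nontrivial.

The torus $T_x$ acts trivially on $L_x$. There are finitely many possibilities for $T_x$ and for its character on $\mathcal O(1)_x$. Since $X^*(T)\to X^*(T_x)$ is surjective, $L$ must lie in one of finitely many proper subspaces of $\operatorname{Pic}^{\mathrm{GL}_n}(F)_{\mathbf Q}$.

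Choose an ample $L$ outside these subspaces. Let $D$ be the invariant divisor complementary to $\mathrm{GL}_n\times\mathrm{Fl}\subset F$. On this open set, $L$ descends to an ample bundle on the quotient $\mathrm{Fl}$, so it has a nonzero invariant section. For $a\gg0$, this section extends to $L(aD)$, which is ample and still avoids the subspaces. Thus $F$ itself has semistable points for $L(aD)$, and this linearization satisfies (2). ∎

**Theorem 4.4.2.** Let $X=S/\!\!/G$ be a good quotient of a rationally smooth lci variety by a reductive group. If $X$ has pure dimension $d$, then $\Psi\mathrm{IC}_X$ is monodromy-pure of weight $d$ on every model.

*Proof.* The hypothesis is stable under étale base change on $X$, and $\mathbf D\,\mathrm{IC}_X\simeq\mathrm{IC}_X(d)$. By Corollary 2.2.2 and Lemma 2.1.1(3), it suffices to show that $H^0_c(X,\mathrm{IC}_X)$ is $d$-bounded for affine $X$. In this case $S$ is affine.

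Embed $G$ in $\mathrm{GL}_n$, and replace $S$ by $\mathrm{GL}_n\times^GS$. Passing to connected components, we may assume that $G=\mathrm{GL}_n$ and that $S$ is geometrically irreducible.

Lemma 4.4.1 gives a surjective projective morphism $f\colon Z\to X$ to which Proposition 4.3.1 applies. The variety $Z$ is irreducible and rationally smooth. By the decomposition theorem, $\mathrm{IC}_X$ is a direct summand of ${}^p\mathcal H^d(f_*\Lambda)$. The claim follows. ∎

## 5. Cones and the global conjecture

This section proves Theorem 1.2.1. Let $\mathcal Y\subset\mathbf P^n_{\mathcal O_K}$ be a flat closed subscheme whose generic fiber $Y$ is smooth of pure dimension $d\ge1$. Let $\mathcal C\subset\mathbf A^{n+1}_{\mathcal O_K}$ be its affine cone, with generic fiber $C$. Put
$$\mathcal P=\Psi\Lambda_Y[d],\qquad\mathcal I=\Psi\mathrm{IC}_C.$$
For a linear form $\lambda$ over $k$, let $D_\lambda\subset\mathcal Y_s$ be its zero locus, and let $U_\lambda$ be the affine complement. Define
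$$B_\lambda=H^0_c(U_\lambda,\mathcal P),\qquad V_\lambda=\ker\bigl(B_\lambda\to H^0(\mathcal Y_s,\mathcal P)=H^d(Y)\bigr).$$
By Theorem 4.2.1 and Lemma 2.1.2, $B_\lambda$ is $d$-bounded. Fix a nontrivial additive character of $k$, and let $\mathcal L_\lambda$ be the Artin–Schreier sheaf of $\lambda$ on $\mathcal C_s$.

### 5.1. The Fourier transform of the cone

**Lemma 5.1.1.** For every $\lambda$, there is an equivariant isomorphism
$$H^0_c(\mathcal C_s,\mathcal I\otimes\mathcal L_\lambda)\simeq V_\lambda(-1).$$

*Proof.* Let $q\colon\widetilde{\mathcal C}\to\mathcal Y$ be the tautological line bundle, with zero section $z$. Let $\pi\colon\widetilde{\mathcal C}\to\mathcal C$ be the contraction, and let $v$ be the vertex of $C$. For a complex $\mathcal G$ on $C$, put
$$\Phi(\mathcal G)=H^0_c(\mathcal C_s,\Psi\mathcal G\otimes\mathcal L_\lambda).$$
Take $\mathcal G=\pi_*\Lambda[d+1]$. We compute the cokernel of $\Phi(v_*v^!\mathcal G)\to\Phi(\mathcal G)$ in two ways.

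First, the decomposition theorem gives $\mathcal G\simeq\mathrm{IC}_C\oplus v_*M$. We have $\Phi(v_*M')=H^0(M')$ for every $M'$, and $v^!\mathrm{IC}_C\in D^{\ge1}$. Our map is thus the inclusion of $H^0(M)$ into $\Phi(\mathrm{IC}_C)\oplus H^0(M)$. Its cokernel is $\Phi(\mathrm{IC}_C)$.

Second, $v_*v^!\mathcal G\to\mathcal G$ is, up to shift, the direct image of the Gysin map $\gamma\colon z_*\Lambda(-1)[-2]\to\Lambda$. This map is defined on all of $\widetilde{\mathcal C}$. By proper and smooth base change, our map is $H^0_c(\widetilde{\mathcal C}_s,-)$ applied to $\gamma\otimes q^*\mathcal P[1]\otimes\pi^*\mathcal L_\lambda$.

The form $\lambda$ is linear on the fibers of $q$, so
$$q_!\pi^*\mathcal L_\lambda\simeq\Lambda_{D_\lambda}(-1)[-2].$$
Under this identification, $\gamma$ induces the restriction $\Lambda_{\mathcal Y_s}(-1)[-2]\to\Lambda_{D_\lambda}(-1)[-2]$. By the projection formula, our map is therefore
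$$H^{-1}(\mathcal Y_s,\mathcal P)(-1)\to H^{-1}(D_\lambda,\mathcal P)(-1).$$
Its cokernel is $V_\lambda(-1)$. ∎

**Lemma 5.1.2.** For all $\lambda$ in a dense open of the space of linear forms, the following hold.

1. $\mathrm{gr}_i(V_\lambda(-1))\simeq H^0_c(\mathcal C_s,\mathrm{gr}_i\mathcal I\otimes\mathcal L_\lambda)$ for all $i$, compatibly with $N$.
2. The image of $B_\lambda$ in $H^d(Y)$ is the primitive cohomology $H^d_{\mathrm{prim}}(Y)$.

Here we extend $K$ to make $\lambda$ rational.

*Proof.* The Fourier transform of $\mathrm{gr}_i\mathcal I$ is perverse and pure of weight $i+n+1$ [KL, §2]. On a dense open, all these transforms are shifted lisse sheaves. There $R\Gamma_c(\mathcal C_s,\mathrm{gr}_i\mathcal I\otimes\mathcal L_\lambda)$ lies in degree $0$ and is pure of weight $i$. This gives (1).

Let $\iota\colon D_\lambda\to\mathcal Y_s$ be the inclusion. For general $\lambda$, the map $\iota^*\mathcal P\to\iota^!\mathcal P(1)[2]$ is an isomorphism. Indeed, the analogous statement holds for the universal hyperplane section, which is a smooth relative divisor over $\mathcal Y_s$, and generic base change applies.

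The Gysin map $H^0(D_\lambda,\mathcal P)\to H^2(\mathcal Y_s,\mathcal P)(1)$ is then injective, since $H^1(U_\lambda,\mathcal P)=0$. Its composite with restriction is cup product with the hyperplane class. So the image of $B_\lambda$, which is the kernel of restriction, equals $H^d_{\mathrm{prim}}(Y)$. ∎

**Corollary 5.1.3.** The sheaf $\mathcal I$ is $(d+2)$-bounded.

*Proof.* By Theorem 4.2.1, the kernel of $N^r$ on $\mathrm{gr}_{d+2+r}\mathcal I$ is supported at the vertex. Take $\lambda$ general. By Lemma 5.1.2(1) and left exactness of $H^0_c$, the stalk of this kernel is the kernel of $N^r$ on $\mathrm{gr}_{d+2+r}(V_\lambda(-1))$. It vanishes because $V_\lambda\subset B_\lambda$ is $d$-bounded. ∎

### 5.2. The tensor square

Boundedness does not pass to quotients in general. The next lemma gives a condition on the tensor square under which it does.

**Lemma 5.2.1.** Let $0\to V\to B\to H\to0$ be an exact sequence of mixed Galois representations. Suppose that

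1. $V$ is monodromy-pure of weight $d-1$;
2. $B$ is $d$-bounded;
3. $F=V\otimes B+B\otimes V\subset B\otimes B$ is $(2d-1)$-bounded.

Then $H$ is $d$-bounded.

*Proof.* Fix a Frobenius lift and trivialize the Tate twist. Write $V_a,B_a,H_a$ for the sums of the generalized eigenspaces of weight $d+a$. The operator $N$ lowers $a$ by $2$. By (1), the map $N^b\colon V_{b-1}\to V_{-b-1}$ is bijective for all $b\ge0$.

Let $r\ge1$, and let $\bar x\in H_r$ satisfy $N^r\bar x=0$. Lift it to $x\in B_r$. Then
$$N^{r+1}x\in V_{-r-2}=N^{r+1}V_r.$$
After changing the lift, we may assume that $N^{r+1}x=0$. Since $N^rx\in V_{-r}$, there is $v\in V_{r-2}$ with $N^{r-1}v=N^rx$. In particular $N^rv=0$.

The element $y=x\otimes v-v\otimes x$ lies in $F$ and has weight $(2d-1)+(2r-1)$. Expand $N^{2r-1}y$ by the Leibniz rule. A nonzero term can have at most $r$ factors of $N$ on $x$ and at most $r-1$ on $v$. Hence
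$$N^{2r-1}y=\binom{2r-1}{r}\bigl(N^rx\otimes N^{r-1}v-N^{r-1}v\otimes N^rx\bigr)=0.$$
By (3), $y=0$, so $x$ and $v$ are linearly dependent. They have different weights, so one of them is zero. If $v=0$, then $N^rx=0$, and $x=0$ by (2). In either case $\bar x=0$. ∎

**Theorem 5.2.2.** Suppose that Conjecture 1.1.1 holds for two models: the cone over $\mathcal Y$, and the cone over the Segre embedding of $\mathcal Y\times\mathcal Y$. Then $H^d_{\mathrm{prim}}(Y)$ is monodromy-pure of weight $d$.

*Proof.* Take $\lambda$ as in Lemma 5.1.2. We obtain an exact sequence
$$0\to V_\lambda\to B_\lambda\to H^d_{\mathrm{prim}}(Y)\to0,$$
in which $B_\lambda$ is $d$-bounded. Since $\mathcal I$ is monodromy-pure of weight $d+1$, Lemma 5.1.2(1) shows that $V_\lambda$ is monodromy-pure of weight $d-1$.

On $\mathcal Y\times\mathcal Y$, consider the special linear form $\lambda\otimes\lambda$. Its nonvanishing locus is $U_\lambda\times U_\lambda$. The Künneth formula and Artin vanishing give
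$$B_{\lambda\otimes\lambda}=B_\lambda\otimes B_\lambda,\qquad V_{\lambda\otimes\lambda}=V_\lambda\otimes B_\lambda+B_\lambda\otimes V_\lambda.$$
The nearby cycles of the intersection complex of the second cone are monodromy-pure of weight $2d+1$. They remain so after tensoring with an Artin–Schreier sheaf. Lemma 5.1.1 holds for every linear form, so Lemma 2.1.2 shows that $V_{\lambda\otimes\lambda}$ is $(2d-1)$-bounded.

By Lemma 5.2.1, $H^d_{\mathrm{prim}}(Y)$ is $d$-bounded. By hard Lefschetz, cup product is a perfect pairing on it with values in $\Lambda(-d)$. Lemma 2.1.1(3) finishes the proof. ∎

**Corollary 5.2.3.** The three statements of Theorem 1.2.1 are equivalent.

*Proof.* Assume (1). Let $U$ be affine of pure dimension $d$, and let $\widetilde U$ be a projective resolution of $U_{\mathrm{red}}$. Then $H^0_c(U,\mathrm{IC}_U)$ is a direct summand of $H^d_c(\widetilde U)$. The latter is $d$-bounded by Lemma 3.1.2, applied to a normal crossings compactification. Now (2) follows from Corollary 2.2.2 and Lemma 2.1.1(3).

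Clearly (2) implies (3).

Assume (3), and let $Y$ be smooth and projective of pure dimension $d$. We argue by induction on $d$, the case $d=0$ being trivial. Theorem 5.2.2, applied to the closure of $Y$ in $\mathbf P^n_{\mathcal O_K}$, treats $H^d_{\mathrm{prim}}(Y)$. For $j<d$, hard Lefschetz makes $H^j(Y)$ a direct summand of the cohomology of a smooth hyperplane section. The Lefschetz decomposition gives the rest of $H^*(Y)$.

Finally, by Chow's lemma and resolution of singularities, the cohomology of a smooth proper variety is a direct summand of that of a smooth projective variety. ∎

## 6. Questions

By Theorem 1.2.1, removing all hypotheses on the singularities in Theorem 1.1.2 requires proving Deligne's conjecture. Two intermediate problems are not settled by our methods.

**Question 6.1.** Does Conjecture 1.1.1 hold for every variety with a semismall projective resolution?

**Question 6.2.** Our results for singular generic fibers concern algebraic models, and hence locally algebraizable formal schemes. Does Theorem 1.1.5 hold for every admissible formal scheme with lci generic fiber?
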